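# Global weak solutions for compressible fluids with anisotropic or power-law viscosity and general inflow–outflow data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct global weak solutions of the three-dimensional isentropic Navier–Stokes system for two classes of viscous stress outside the Lions–Feireisl theory. The first consists of all bounded, measurable, coercive viscosity tensors, with no smallness condition on the anisotropy, for $\gamma>4/3$. The second consists of all monotone stresses of power growth $r>11/5$, with no constraint on $\operatorname{div}u$, for $\gamma$ above an explicit threshold. The initial and inflow–outflow data may be large, and vacuum is allowed. The equations hold without defect measures.

## 1. The result

Let $\Omega\subset\mathbb R^3$ be a bounded $C^2$ domain, let $T>0$, and put $Q=(0,T)\times\Omega$. We consider

$$
\partial_t\rho+\operatorname{div}(\rho u)=0,\qquad 
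\partial_t(\rho u)+\operatorname{div}(\rho u\otimes u)+\nabla p(\rho)=\operatorname{div}S(t,x,\nabla u),\qquad p(\rho)=\rho^\gamma, \tag{1.1}
$$

$$
u=u_B\ \text{on }\partial\Omega,\qquad \rho=\rho_B\ \text{on }\Gamma_{\rm in}=\{u_B\cdot n<0\},\qquad (\rho,\rho u)|_{t=0}=(\rho_0,\rho_0u_0). \tag{1.2}
$$

The data satisfy

$$u_B\in C_c^1(\mathbb R^3;\mathbb R^3),\quad 0\le\rho_B\in L^\infty(\Gamma_{\rm in}),\quad 0\le\rho_0\in L^\gamma(\Omega),\quad \rho_0|u_0|^2\in L^1(\Omega).$$

The stress $S(t,x,G)\in\mathbb R^{3\times3}$ is measurable in $(t,x)$ and continuous in $G$. Writing $G^\circ$ for the trace-free symmetric part of $G$, we assume, with $c>0$,

$$
(S(G)-S(G')):(G-G')\ge0,\qquad S(G):G\ge c|G^\circ|^r-C,\qquad |S(G)|\le C(1+|G|^{r-1}). \tag{1.3}
$$

Put $v=u-u_B$, $H(z)=z\int_0^zp(s)s^{-2}ds$ and $\mathcal Lf=\partial_tf+\operatorname{div}(fu)$. We say that $\mathcal Lf\le g$ *with data* $(f_0,f_B)$ if

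$$
-\iint_Q f(\partial_t\varphi+u\cdot\nabla\varphi)\le\iint_Q g\varphi+\int_\Omega f_0\varphi(0)+\int_0^T\!\!\int_{\Gamma_{\rm in}}f_B|u_B\cdot n|\varphi
$$

for all $0\le\varphi\in C^1_c([0,T)\times(\Omega\cup\Gamma_{\rm in}))$. Equality is defined in the same way. Let $\mathcal C$ be the set of $B\in C^1[0,\infty)$ whose derivative is constant for large arguments.

**Definition.** A *renormalized weak solution* is a pair $(\rho,u)$ such that:

- $0\le\rho\in C_w([0,T];L^\gamma)$, $v\in L^r(0,T;W^{1,r}_0)$ and $\rho|u|^2\in L^\infty(0,T;L^1)$;
- $\mathcal LB(\rho)=(B(\rho)-\rho B'(\rho))\operatorname{div}u$ with data $(B(\rho_0),B(\rho_B))$, for every $B\in\mathcal C$;
- the momentum equation, with its initial datum, holds against test functions in $C_c^\infty([0,T)\times\Omega)$.

With $\mathcal E=\int_\Omega(\frac12\rho|v|^2+H(\rho))$ and $\Lambda\ge0$, the energy inequality is

$$
\begin{aligned}
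e^{-\Lambda\tau}\mathcal E(\tau)&+\int_0^\tau e^{-\Lambda t}\Big(\Lambda\mathcal E+\int_\Omega\big[S(\nabla u):\nabla v+p(\rho)\operatorname{div}u_B+\rho v\cdot(u\cdot\nabla)u_B\big]\Big)dt\\
&\le\mathcal E_0+\int_0^\tau e^{-\Lambda t}\int_{\Gamma_{\rm in}}H(\rho_B)|u_B\cdot n|\,dt\qquad\text{for a.e. }\tau .
\end{aligned}\tag{1.4}
$$

The usual form is $\Lambda=0$.

**Theorem.** *Assume (1.3) and one of the following conditions.*

**(L)** *$S(t,x,G)=A(t,x)G$ is linear, $r=2$, and $\gamma>4/3$.*

**(N)** *$r>11/5$, and $\gamma>\dfrac{3(r-1)}{5r-11}$ if $r\le3$, or $\gamma>\dfrac r{r-1}$ if $r\ge3$.*

*Then (1.1)–(1.2) has a renormalized weak solution. It satisfies (1.4) for every $\Lambda\ge C(\gamma,r)\|\nabla u_B\|_\infty$. In case (N), and in case (L) with $\gamma>3/2$, it satisfies (1.4) for every $\Lambda\ge0$.*

Case (L) includes the operator $\mu_h(\partial_1^2+\partial_2^2)+\mu_v\partial_3^2+\lambda\nabla\operatorname{div}$ with arbitrary $\mu_h,\mu_v>0$ and $\lambda\ge0$. It also includes discontinuous viscosity coefficients and the exponent $\gamma=7/5$ of air. Case (N) includes $S=|Du|^{r-2}Du$, where $Du$ is the symmetric gradient, and the Ladyzhenskaya–Smagorinsky stresses.

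### Previous results

*Isotropic Newtonian stress.* Lions [18] proved existence for $\gamma\ge9/5$, and Feireisl, Novotný and Petzeltová [14] for $\gamma>3/2$. Hong, Peng and Zhu [16] recently reached $\gamma>4/3$ on the torus, and state an extension to bounded domains in a remark. Liu and Zhang [19] reached $\gamma>9/8$ on $\mathbb R^3$. With general inflow–outflow data the known range is $\gamma>3/2$, due to Chang, Jin and Novotný [8] and to Kwon, Novotný and Satko [17]. The latter paper is our starting point.

*Anisotropic stress.* Here Lions' effective viscous flux identity becomes nonlocal. Bresch and Jabin [7] proved existence on the torus for spatially constant coefficients, under a smallness condition on the anisotropy and for $\gamma>2+\sqrt{10}/2$. Bresch and Burtea treated the Stokes system without inertia [4], stationary flows [5], and small-energy solutions [6].

*Nonlinear stress.* Weak solutions are known for stresses of exponential growth (Mamontov [20]) and for singular laws that force $\operatorname{div}u$ to be bounded (Feireisl, Liao and Málek [12]). For general growth, Abbatiello, Feireisl and Novotný [1] constructed *dissipative* solutions, whose momentum equation contains an undetermined Reynolds stress.

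To my knowledge, both (L) and (N) are new even for $u_B=0$. With inflow and outflow, the range $4/3<\gamma\le3/2$ is new even for the isotropic stress. The theorem does not lower the exponent $9/8$ of [19], and it does not cover nonlinear laws with $r\le11/5$.

### Method

Let $\delta=\overline{H(\rho)}-H(\rho)\ge0$ be the internal energy stored in the oscillations of an approximating sequence. We show that

$$\mathcal L\delta+(\gamma-1)\,\delta\operatorname{div}u\le0.$$

Then $\delta^{1/\gamma}$ is a subsolution of the continuity equation, so $\delta=0$. This last step, and the idea of comparing energy balances, come from Bresch and Burtea [4]. In the presence of inertia there are two further obstacles.

1. In case (L) the pressure is not known to be square integrable, so the energy balances cannot be compared. We show that the *oscillation* of the pressure is square integrable, adapting Feireisl's oscillation estimate [11]. The nonlocal term then becomes a nonnegative quadratic form.
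2. In case (N) the velocity may oscillate in time on the vacuum set, which creates an unknown energy flux. We show by a blow-up argument that this flux cannot feed oscillations in the fluid.

**Notation and standard tools.** We write $(\nabla u)_{ik}=\partial_ku_i$, $d(x)=\operatorname{dist}(x,\partial\Omega)$, and $\langle f\rangle$ for the mean over $\Omega$. We extend $u$ by $u_B$ outside $\Omega$. We use Korn's inequality $\|\nabla v\|_r\le C\|(\nabla v)^\circ\|_r$ on $W_0^{1,r}$.

The Bogovskii operator $\mathcal B$ is a right inverse of the divergence. For $1<s<\infty$ it maps mean-zero $L^s$ boundedly into $W^{1,s}_0$. It also maps the elements of $(W^{1,s'})^*$ that annihilate constants boundedly into $L^s$ [13, 15].

An exponent $\ell$ is *admissible* if $r<\ell<\infty$ and $1/\ell>1/r-1/3$. For $r>2$ and admissible $\ell$, set

$$\mathcal J=L^{r/(r-2)}(0,T;L^a),\qquad \tfrac1a=1-\tfrac1r-\tfrac1\ell .$$

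If $r\ge4$, then $L^2(Q)\subset\mathcal J$.

Let $T_1$ be smooth, concave and nondecreasing, with $T_1(z)=z$ on $[0,1]$ and $T_1$ constant on $[3,\infty)$. Put $T_k(z)=kT_1(z/k)$. For the pressure $p$ in use, define

$$H^{(k)}(z)=z\int_0^zT_k(p(s))s^{-2}ds.$$

Then $H^{(k)}\in\mathcal C$ and $z(H^{(k)})'-H^{(k)}=T_k\circ p$. Both $H^{(k)}$ and $H-H^{(k)}$ are convex and nonnegative.

## 2. Three lemmas

In this section $v\in L^r(0,T;W_0^{1,r})$.

**Lemma 2.1 (renormalization with data).** *For $i=1,2$, let $0\le f_i\in L^{r'}(Q)$ and $g_i\in L^1(Q)$. Suppose $\mathcal Lf_i\le g_i$ with nonnegative data in $L^1\times L^\infty$. Let $B\in C^1([0,\infty)^2)$ have bounded gradient, and let it be nondecreasing in each variable whose relation is not an equality. Then*

$$\mathcal LB(f)\le\nabla B(f)\cdot g+(B(f)-f\cdot\nabla B(f))\operatorname{div}u$$

*with data $(B(f_0),B(f_B))$. If both relations are equalities, so is the conclusion.*

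*Proof.* As in [8], we extend across the inflow boundary. By Gagliardo's theorem, $f_B$ is the trace of a bounded nonnegative $W^{1,1}$ function $f_e$ on $\mathbb R^3\setminus\overline\Omega$. Set $f=f_e$ there, with source $1_{t>0}\operatorname{div}(f_eu_B)$. For $t<0$ set $u=0$ and $g=0$, and set $f=f_0$ in $\Omega$.

The boundary and initial terms cancel. The relations therefore hold in distributions on the open set

$$U=(-\infty,T)\times\big(\mathbb R^3\setminus(\partial\Omega\setminus\Gamma_{\rm in})\big).$$

Mollify in space. The commutators tend to zero in $L^1_{\rm loc}$ by the DiPerna–Lions lemma [9], so the chain rule gives the conclusion on $U$. Finally, subtract the identities satisfied by $B(f)$ for $t<0$ and outside $\Omega$. ∎

**Lemma 2.2 (vanishing).** *Let $0\le\delta\in L^{r'}(Q)$ and $c_*\in L^\infty(Q)$ satisfy $\mathcal L\delta\le-c_*\delta\operatorname{div}u$ with zero data. Suppose that one of the following holds:*

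1. *$c_*=\gamma-1$ is a positive constant;*
2. *$\delta=0$ on $\{\rho=0\}$, where $0\le\rho\in L^{r'}(Q)$ solves $\mathcal L\rho=0$ with data in $L^1\times L^\infty$.*

*Then $\delta=0$.*

*Proof.* We first show that if $F\ge0$ is bounded and $\mathcal LF\le g$ with zero data, then

$$\int_\Omega F(\tau)\le\|g\|_{L^1(Q)}\quad\text{for a.e. }\tau.\tag{2.1}$$

Given $\eta>0$, choose a smooth $0\le\omega\le1$ which equals one near $\partial\Omega\setminus\Gamma_{\rm in}$, and such that $u_B\cdot n>-\eta$ on $\partial\Omega\cap\operatorname{supp}\omega$. Let $\theta$ be smooth and nonincreasing, equal to one on $[0,\frac12]$ and to zero on $[1,\infty)$. Test with $1-\omega\,\theta(d/h)$. Since $\nabla d=-n$ on $\partial\Omega$, the flux term is at most

$$C\eta+o_h(1)+C\iint_{\{d<h\}}\big(|v|/d+|u|\big).$$

Hardy's inequality lets us send $h\to0$. Sending $\eta\to0$ then gives (2.1).

In case 1, choose a bounded nondecreasing $B_\eta\in\mathcal C$ with $B_\eta(z)=z^{1/\gamma}$ on $[\eta,1/\eta]$ and $0\le B_\eta+zB_\eta'\le Cz^{1/\gamma}$. Lemma 2.1 gives

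$$\mathcal LB_\eta(\delta)\le(B_\eta-\gamma\delta B_\eta')\operatorname{div}u\le C\big(\eta^{1/\gamma}+\delta^{1/\gamma}1_{\delta>1/\eta}\big)|\operatorname{div}u|.$$

The right side tends to zero in $L^1$ as $\eta\to0$, so (2.1) gives $\delta=0$.

In case 2, take $b(\rho)=\rho/(1+\rho/k)$ and $f(\delta)=\delta/(\delta+\eta)$. Then

$$\mathcal L(bf)\le(b-\rho b')f\operatorname{div}u-(1+c_*)\,b\,\delta f'\operatorname{div}u.$$

As $\eta\to0$, $\delta f'(\delta)\to0$ boundedly. Hence

$$\int_\Omega b(\rho)1_{\delta>0}(\tau)\le\|(b-\rho b')\operatorname{div}u\|_{L^1(Q)}.$$

Since $0\le b-\rho b'\le\min(\rho,\rho^2/k)$, the right side tends to zero as $k\to\infty$. Thus $\rho1_{\delta>0}=0$, and so $\delta=0$. ∎

The next lemma concerns the system

$$\partial_t\rho+\operatorname{div}j=0,\qquad \partial_t(\rho v)+\operatorname{div}(v\otimes j)+(j\cdot\nabla)u_B=\operatorname{div}\Sigma.\tag{2.2}$$

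For $j=\rho u$ and $\Sigma=S-pI$, this is (1.1).

**Lemma 2.3 (kinetic energy, with vacuum).** *Let $r>2$, and let $\ell$ be admissible with $1/\gamma+2/\ell\le1$. Suppose (2.2) holds in $\mathcal D'(Q)$, with $0\le\rho\in L^\infty L^\gamma$, $\rho|v|^2\in L^\infty L^1$ and $j\in\mathcal J$. Let $\varphi=\chi(t)\zeta(x)$, where $0\le\chi\in C_c^\infty(0,T)$ and $0\le\zeta\in C^1(\overline\Omega)$. If $\Sigma\in L^{r'}$ near $\operatorname{supp}\varphi$, then*

$$\iint\Sigma:(\varphi\nabla v+v\otimes\nabla\varphi)=\iint\Big[\tfrac12|v|^2(\rho\,\partial_t\varphi+j\cdot\nabla\varphi)-\varphi\,v\cdot(j\cdot\nabla)u_B\Big].\tag{2.3}$$

*Proof.* We use convex duality, in the spirit of Alt and Luckhaus [3]. For a fixed $w\in W_0^{1,r}$, test the two equations with $\frac12\zeta|w|^2$ and $\zeta w$. Outside a null set of times independent of $w$,

$$\Big[\int\zeta\rho\,(v\cdot w-\tfrac12|w|^2)\Big]_{t_1}^{t_2}=\int_{t_1}^{t_2}\mathcal G(s;w)\,ds,$$

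where

$$\mathcal G(s;w)=\int\Big[(v\otimes j-\Sigma):\nabla(\zeta w)-\zeta w\cdot(j\cdot\nabla)u_B-j\cdot\nabla(\tfrac12\zeta|w|^2)\Big](s).$$

At time $t$, the integral on the left is at most $e(t)=\frac12\int\zeta\rho|v|^2$, with equality for $w=v(t)$. Therefore

$$\int_t^{t+h}\mathcal G(s;v(t))\,ds\le e(t+h)-e(t)\le\int_t^{t+h}\mathcal G(s;v(t+h))\,ds.$$

Multiply by $\chi(t)/h$, integrate, and let $h\to0$. By Hölder's inequality and continuity of translations in $L^rW^{1,r}$, both outer terms tend to $\int\chi\,\mathcal G(t;v(t))\,dt$. This is (2.3). ∎

## 3. Approximate solutions

Fix $q=r+\gamma+2$ and $\beta=q-1$. For $0<\alpha<1$ put

$$S_\alpha(G)=S(G)+\alpha|G|^{q-2}G,\qquad p_\alpha(z)=z^\gamma+\alpha(z^2+z^\beta),$$

and let $H_\alpha$ correspond to $p_\alpha$. Replace $\rho_0$, $v_0=u_0-u_B$ and $\rho_B$ by

$$\min(\rho_0,\alpha^{-1/(2\beta)})+\alpha,\qquad v_01_{|v_0|\le\alpha^{-1/4}},\qquad\rho_B+\alpha.$$

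As $\alpha\to0$, the initial density and momentum converge in $L^1$, and the initial energy converges to $\mathcal E_0$.

We use a variant of the scheme of [8, 17]. It is (2.2) with

$$j=\rho u-\varepsilon\nabla\rho,\qquad\Sigma=S_\alpha(\nabla u)-p_\alpha(\rho)I,\qquad j\cdot n=\rho(u_B\cdot n)^+-\rho_B(u_B\cdot n)^-\ \text{on }\partial\Omega.\tag{3.1}$$

**Proposition 3.1.** *For fixed $\alpha$ and small $\varepsilon>0$, this problem has a weak solution with the following properties.*

**(a)** *Uniformly in $\varepsilon$: $\rho\in L^\infty L^\beta\cap L^q(Q)$, $\rho|v|^2\in L^\infty L^1$, $v\in L^qW_0^{1,q}$ and $\sqrt\varepsilon\,\nabla\rho\in L^2(Q)$.*

**(b)** *The inequality*

$$\mathcal LB(\rho)-\varepsilon\Delta B(\rho)+(\rho B'-B)\operatorname{div}u\le0\tag{3.2}$$

*holds with data for $B=H_\alpha^{(k)}$, the diffusion term being read as $\varepsilon\iint\nabla B(\rho)\cdot\nabla\varphi$. It holds in $\mathcal D'(Q)$ for $B=H_\alpha$.*

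**(c)** *For every $\Lambda\ge0$, (1.4) holds for $S_\alpha,p_\alpha,H_\alpha$, up to an error $O(\sqrt\varepsilon)$.*

*Proof.* **Galerkin solutions.** Take increasing finite-dimensional spaces $X_N\subset C_c^\infty(\Omega;\mathbb R^3)$ whose union is dense in $W_0^{1,q}$. Given $v\in C([0,T];X_N)$, the linear parabolic problem for $\rho$ has a unique solution in $L^2H^1\cap H^1(H^1)^*$. By the maximum principle it is bounded above and away from zero. Schauder's theorem then gives a local solution of the projected momentum equation, exactly as in [8, §4]; this step does not use linearity of the stress. The initial velocity is the $L^2(\rho_0dx)$ projection of $v_0$.

For convex $B$ and $\psi\ge0$, testing the parabolic equation with $B'(\rho)\psi$ gives

$$
\begin{aligned}
\frac d{dt}\int B\psi\le{}&\int(Bu-\varepsilon\nabla B(\rho))\cdot\nabla\psi-\int\psi\big[(\rho B'-B)\operatorname{div}u+\varepsilon B''|\nabla\rho|^2\big]\\
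&+\int_{\partial\Omega}\psi\big[B(\rho_B)(u_B\cdot n)^--B(\rho)(u_B\cdot n)^+\big].
\end{aligned}\tag{3.3}
$$

Take $B=H_\alpha$ and $\psi=1$, and add the momentum equation tested with $v$. We obtain the differential form of (1.4), with two additional nonnegative terms on the left,

$$\varepsilon\int H_\alpha''|\nabla\rho|^2\quad\text{and}\quad\int_{\partial\Omega}H_\alpha(\rho)(u_B\cdot n)^+,$$

and with the error $\varepsilon\int v\cdot(\nabla\rho\cdot\nabla)u_B$ on the right. Since $H_\alpha''\ge2\alpha$, the error can be absorbed for small $\varepsilon$.

Gronwall's lemma now gives global existence and all the bounds in (a) except $\rho\in L^q(Q)$. It follows that $j$ is bounded in $L^2(Q)$ and $\partial_t\rho$ in $L^2(H^1)^*$, uniformly in $N$ and $\varepsilon$. For fixed $\varepsilon$, $\rho^{\beta/2}$ is bounded in $L^2H^1$, so $p_\alpha(\rho)$ is bounded in $L^{5/3}(Q)$.

**The limit $N\to\infty$.** By the Aubin–Lions lemma, $\rho_N\to\rho$ a.e. along a subsequence. Hence $p_\alpha(\rho_N)$ converges strongly in $L^{q'}$. The momentum equation gives $\rho_Nv_N\to\rho v$ in $C_wL^{2\beta/(\beta+1)}$, and so $\rho_Nv_N\otimes v_N\rightharpoonup\rho v\otimes v$. Also

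$$v_N\otimes\nabla\rho_N=\nabla(\rho_Nv_N)-\rho_N\nabla v_N\rightharpoonup v\otimes\nabla\rho.$$

Both products are bounded in $L^{q'}(Q)$. Thus the limit solves (2.2), with $S_\alpha(\nabla u)$ replaced by the weak limit $\overline S$.

Identity (2.3) with $\zeta=1$ holds for the Galerkin solutions. It holds for the limit by Lemma 2.3, applied with exponent $q$ and large $\ell$. Comparing the two gives

$$\iint\chi\,S_\alpha(\nabla u_N):\nabla u_N\to\iint\chi\,\overline S:\nabla u.$$

Minty's argument yields $\overline S=S_\alpha(\nabla u)$. Properties (b) and (c) follow from (3.3) and lower semicontinuity.

**The $L^q$ bound.** Test the momentum equation with $\phi=\mathcal B[\rho-\langle\rho\rangle]$. We have $\|\nabla\phi\|_{L^q(Q)}\le C\|\rho\|_{L^q(Q)}$, which is finite because $q\le5\beta/3$. Moreover, $\partial_t\phi$ and $\rho v$ are bounded in $L^2(Q)$, and $\phi$ is bounded. Therefore

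$$\alpha\|\rho\|_{L^q(Q)}^q\le C(1+\|\rho\|_{L^q(Q)}),$$

with $C$ independent of $\varepsilon$. ∎

An **$\alpha$-solution** is a renormalized weak solution for $S_\alpha,p_\alpha$ and the regularized data, with $v\in L^qW_0^{1,q}$ and $\rho\in L^\infty L^\beta\cap L^q(Q)$, which satisfies (1.4) for all $\Lambda\ge0$. We obtain such solutions in §§5–7 by letting $\varepsilon\to0$. That limit does not use §4.

## 4. Estimates independent of $\alpha$

For $\alpha$-solutions, (1.4) and Gronwall's lemma give

$$\operatorname*{ess\,sup}_t\int_\Omega\big(\rho|u|^2+p_\alpha(\rho)\big)+\iint_Q\big(|\nabla u|^r+\alpha|\nabla u|^q\big)\le C.\tag{4.1}$$

In particular, the artificial stress is $O(\alpha^{1/q})$ in $L^{q'}(Q)$.

**Proposition 4.1.** *Along a sequence of $\alpha$-solutions with $\alpha\to0$, there are an admissible $\ell$ and $s>1$ such that*

$$\rho u\ \text{is bounded in }L^{r'}(0,T;L^{\ell'}_{\rm loc}),\qquad p_\alpha(\rho)\ \text{is bounded in }L^s_{\rm loc}(Q).\tag{4.2}$$

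*In case (N), moreover, $1/\gamma+2/\ell<1$ and $\rho u$ is bounded in $\mathcal J$. The products $p_\alpha(\rho)|u|$ are then locally equi-integrable, and weak limits of $p_\alpha(\rho)$ belong to $L^{r'}_{\rm loc}(Q)$.*

### Proof in case (N)

For $r\le3$, write

$$\rho|u|=\rho^{(r-1)/2}(\sqrt\rho\,|u|)^{3-r}|u|^{r-2}.$$

This is bounded in $\mathcal J$ provided

$$\frac{r-1}{2\gamma}+\frac{3-r}2+\frac{r-2}\ell\le1-\frac1r-\frac1\ell.$$

For $1/\ell$ close to $1/r-1/3$, this follows from $\gamma>3(r-1)/(5r-11)$. For $r>3$, $\rho u$ is bounded in $L^rL^\gamma$, which embeds in $\mathcal J$ for large $\ell$ because $\gamma>r'$. In both cases we may assume $1/\gamma+2/\ell<1$. Also $\mathcal J\subset L^{r'}L^{\ell'}$.

Define $b=b(\rho)>0$ by

$$b^{r-1}+\alpha b^{q-1}=1+p_\alpha(\rho).$$

Then $|\rho b'|\le Cb$ uniformly in $\alpha$, and $b'$ is bounded for fixed $\alpha$. Let $\zeta\in C_c^\infty(Q)$ with $0\le\zeta\le1$, and put

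$$z=\zeta^2b,\qquad I=\iint\zeta^2(b^r+\alpha b^q)=\iint(1+p_\alpha)z<\infty.$$

By Lemma 2.1, $\mathcal Lz=g$ with $|g|\le C\zeta b(1+|u|+|\nabla u|)$.

Set $\phi=\mathcal B[z-\langle z\rangle]$, so that $\partial_t\phi=-\mathcal B[\operatorname{div}(zu)]+\mathcal B[g-\langle g\rangle]$. Since $W^{1,r/2}\subset L^{a'}$, at a.e. time

$$\|\partial_t\phi\|_{a'}+\|u\cdot\nabla\phi\|_{a'}\le C\|\zeta b\|_r(1+\|u\|_{W^{1,r}}).$$

Test the momentum equation with $\phi$. The inertial terms, the mean-value term and the physical stress contribute at most $CI^{1/r}$. The artificial stress contributes at most $CI^{1/q}$. Hence $I\le C$.

Locally, therefore, $1+p_\alpha=p^1+p^2$, where $p^1=b^{r-1}$ is bounded in $L^{r'}$ and $p^2=\alpha b^{q-1}$ is $O(\alpha^{1/q})$ in $L^{q'}$. This proves (4.2) and the assertion about weak limits.

Both $p^1$ and $p^2$ are also bounded in $L^\infty L^1$. Interpolating, and using $u\in L^rL^\ell$ with $\ell>r$, we find that $p^1|u|$ is locally bounded in some $L^s$ with $s>1$.

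For $p^2$, use $\|u\|_\infty\le C\|u\|_{W^{1,q}}^\theta\|u\|_r^{1-\theta}$, valid for some $\theta<1$. Choose $\theta<\theta_1\le1$ with $\theta_1/q'+\theta/q+(1-\theta)/r\le1$. Since $\|p^2(t)\|_1\le C\|p^2(t)\|_1^{\theta_1}$, Hölder's inequality gives, locally,

$$\iint p^2|u|\le C\alpha^{(\theta_1-\theta)/q}\to0.\qquad∎$$

### Proof in case (L)

We localize the barycentric transport test of Hong, Peng and Zhu [16], which builds on [2, 21]. We give a complete proof.

**Step 1: a convex potential.** Let $\sigma$ be a compactly supported measure of mass $M$ on $\mathbb R^3$. Let $\lambda$ be Lebesgue measure on the centered ball of volume $M$, and let $K\ge1$. For a coupling $\pi$ of $\sigma$ and $\lambda$, let $V_\pi(x)$ be the conditional mean of $y$ given $x$. Define

$$\mathcal F(\sigma)=\max_\pi\Big\{\int x\cdot y\,d\pi-\frac1{2K}\int|V_\pi|^2d\sigma\Big\}.$$

The maximum exists, because

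$$\tfrac12\int|V_\pi|^2d\sigma=\sup_{W\in C_b}\int\big(W(x)\cdot y-\tfrac12|W(x)|^2\big)d\pi$$

is lower semicontinuous in $\pi$.

Let $\pi$ be a maximizer, and put $V=V_\pi$ and $Z=x-V/K$. By first variation, $\pi$ maximizes $\int Z(x)\cdot y$ among all couplings. Thus $(Z,y)$ is an optimal coupling of its marginals. By Kantorovich duality there is a convex $f$, with Lipschitz constant $C(M)$, such that $y\in\partial f(Z(x))$ for $\pi$-a.e. $(x,y)$. Averaging in $y$ gives $V\in\partial f(x-V/K)$. This means that $V=\nabla f_K$ holds $\sigma$-a.e., where

$$f_K(x)=\min_z\big\{f(z)+\tfrac K2|x-z|^2\big\},\qquad 0\le D^2f_K\le KI.$$

We claim that if $\sigma\ge\varrho\,dx$ with $\varrho\ge0$, then

$$\Delta f_K\ge\min(K,\varrho^{1/3})\quad\text{a.e.}\tag{4.3}$$

Let $E$ be the set where $\partial f(x-\nabla f_K(x)/K)$ is a singleton. For $x\in E$ we have $y=\nabla f_K(x)$ under $\pi$. By the area formula, for Borel $E'\subset E$,

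$$\int_{E'}\varrho\le|\nabla f_K(E')|\le\int_{E'}\det D^2f_K.$$

Hence $\Delta f_K\ge3\varrho^{1/3}$ a.e. on $E$.

For $x\notin E$, that subdifferential contains $\nabla f_K(x)+e$ for some $e\ne0$. Then $\nabla f_K(x+te/K)=\nabla f_K(x)+te$ for $0\le t\le1$. So $K$ is an eigenvalue of $D^2f_K(x)$ wherever this matrix exists. This proves (4.3).

**Step 2: evolution.** Let $O$ be a ball with $3O\Subset\Omega$. Choose $\Phi\in C_c^\infty(2O;\mathbb R^3)$ with $\Phi(x)=x$ on $O$. A subscript $\eta$ denotes mollification in $(t,x)$. Put

$$\varrho=\rho_\eta+\eta,\qquad w=(\rho u)_\eta/\varrho,\qquad \mathsf R=(\rho u\otimes u)_\eta-\varrho\,w\otimes w\ge0.$$

Then

$$\partial_t\varrho+\operatorname{div}(\varrho w)=0,\qquad \varrho(\partial_tw+w\cdot\nabla w)=-\operatorname{div}\big(\mathsf R+(p_\alpha)_\eta I-(S_\alpha)_\eta\big).$$

Let $M$ be a uniform bound for $\int_{3O}\varrho$. Define

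$$\sigma_t=\Phi_\#\big(\varrho(t)1_{3O}\,dx\big)+\Big(M-\int_{3O}\varrho(t)\Big)\delta_0,\qquad F(t)=\mathcal F(\sigma_t),$$

where $\delta_0$ is the Dirac mass at the origin.

Fix $t$, take the optimizer for $\sigma_t$, and let $X_{t'}$ be the flow of $w$ with $X_t=\mathrm{id}$. For $x\in\frac52O$, move the mass at $\Phi(x)$ to $\Phi(X_{t'}(x))$, keeping its partner $y$. For $t'$ near $t$ this gives a coupling of $\sigma_{t'}$ and $\lambda$, because $\Phi=0$ outside $2O$. By Jensen's inequality, the $L^2$ norm of the conditional mean does not increase. Therefore

$$F(t')\ge F(t)+\int_{\frac52O}\nabla f_K(\Phi(x))\cdot\big(\Phi(X_{t'}(x))-\Phi(x)\big)\varrho(t,x)\,dx.$$

For fixed $\eta$, the right side is $C^2$ in $t'$, locally uniformly in $t$. So $F$ is semiconvex, and $|F'|\le C\|(\rho u)_\eta\|_1\le C$. Put $\psi=f_K\circ\Phi$. At a.e. $t$,

$$F''(t)\ge\int\big(\mathsf R+(p_\alpha)_\eta I-(S_\alpha)_\eta\big):D^2\psi-C\int_{3O}\varrho|w|^2.$$

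The function $\psi$ is constant outside $2O$, and $-CI\le D^2\psi\le CKI$. Since $\int\Delta\psi=0$, it follows that $\|D^2\psi\|_1\le C$. Hence $\|D^2\psi\|_s\le CK^{1-1/s}$ for $s\ge1$. By (4.1) and (4.3),

$$\int_O(p_\alpha)_\eta\min(K,\varrho^{1/3})\le F''+C+CK^{1/2}\|S(\nabla u)_\eta\|_2+CK^{1-1/q}\|(\alpha|\nabla u|^{q-1})_\eta\|_{q'}.$$

Semiconvexity and $|F'|\le C$ bound the time integral of the pointwise derivative $F''$ from above. Integrating and letting $\eta\to0$, we obtain

$$\int_0^T\!\!\int_Op_\alpha(\rho)\min(K,\rho^{1/3})\le C\big(K^{1/2}+\alpha^{1/q}K^{1-1/q}\big).$$

**Step 3: tails.** Take $K=R^{1/3}$ with $R\ge1$. On $(0,T)\times O$,

$$\iint_{\{\rho>R\}}p_\alpha(\rho)\le C\big(R^{-1/6}+\alpha^{1/q}R^{-1/(3q)}\big).$$

Since $p_\alpha\le C(1+\rho^\beta)$, this gives the pressure bound in (4.2).

On $\{\rho>R\}$ we have both $p_\alpha\ge R^\gamma$ and $p_\alpha\ge\alpha^{1/q}R^{(\gamma+1)/q'}$. Hence

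$$|\{\rho>R\}|\le C\big(R^{-\gamma-1/6}+R^{-(\gamma+1)/q'}\big).$$

Both exponents exceed $3/2$. So $\rho$ is bounded in $L^{s_0}((0,T)\times O)$ for some $s_0\in(3/2,2)$. Writing $\rho u=\sqrt\rho\cdot\sqrt\rho\,u$ gives the first bound in (4.2), with $\ell=2s_0/(s_0-1)<6$. ∎

## 5. The defect inequality

We treat two limits together.

- **Limit I.** Here $\alpha$ is fixed, $\varepsilon_n\to0$, and $(\rho_n,u_n)$ comes from Proposition 3.1. In this limit $r,S,p,H$ stand for $q,S_\alpha,p_\alpha,H_\alpha$, and $\ell$ is large.
- **Limit II.** Here $(\rho_n,u_n)$ are $\alpha_n$-solutions with $\alpha_n\to0$, and $r,S,p,H$ have their original meaning.

Write $S_n,p_n,H_n,j_n$ for the full stress, pressure, internal energy and mass flux of the $n$-th solution.

In Limit I, all the conclusions of Proposition 4.1, including those stated for (N), follow directly from Proposition 3.1(a). The product $p_n|u_n|$ is handled like $p^1|u|$ above. Moreover, $j_n-\rho_nu_n\to0$ in $L^2(Q)$.

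### 5.1. Weak limits

We pass to subsequences freely. In all cases $L^\gamma$ embeds compactly in $(W^{1,r})^*$. Thus

$$\rho_n\to\rho\ \text{in }C_w([0,T];L^\gamma)\cap C([0,T];(W^{1,r})^*),\qquad v_n\rightharpoonup v\ \text{in }L^rW_0^{1,r},\tag{5.1}$$

and $\rho_nu_n\rightharpoonup\rho u$. Let $S(\nabla u_n)\rightharpoonup\overline S$ in $L^{r'}(Q)$.

By (4.2), the momentum equation and the Aubin–Lions lemma, $\rho_nu_n\to\rho u$ strongly in $L^{r'}W^{-1,r'}_{\rm loc}$. Hence $\rho_nu_n\otimes u_n\to\rho u\otimes u$ in distributions. This tensor is bounded in $L^\infty L^1$ and in $L^1L^{s_1}_{\rm loc}$ for some $s_1>1$. After decreasing $s>1$, it is therefore bounded in $L^s_{\rm loc}$.

For smooth $w$ and $0\le\zeta\in C_c^\infty(Q)$, we now have $\iint\zeta\rho_n|u_n-w|^2\to\iint\zeta\rho|u-w|^2$. Approximating $u$ by $w$ in $L^2((1+\rho)\,dt\,dx)$ gives

$$\min(\rho_n,1)|u_n-u|^2\to0\quad\text{in }L^1_{\rm loc}(Q).\tag{5.2}$$

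This has the following consequence.

**(P)** *Let $g_n=G_n(\rho_n)\rightharpoonup g$ in $L^1_{\rm loc}$, where $|G_n(z)|\le Cz$ for $z\le1$. If $F$ is continuous and $g_nF(x,u_n)$ is locally equi-integrable, then $g_nF(x,u_n)\rightharpoonup gF(x,u)$.*

Indeed, $g_n(F(x,u_n)-F(x,u))\to0$ in measure by (5.2). This identifies the weak limit on each set $\{|u|\le L\}$.

Let $(X,Y)$ be distributed according to the Young measure of $(\rho_n,\operatorname{div}u_n)$ at $(t,x)$. We write $\mathbb E$, $\operatorname{Var}$ and $\operatorname{Cov}$ for the corresponding moments, and $\overline B=\mathbb EB(X)$. In Limit II the artificial pressure tends to zero in measure, hence in $L^s_{\rm loc}$ after decreasing $s$ again. In both limits, therefore, $p_n\rightharpoonup\overline p$ and $H_n\rightharpoonup\overline H$ locally.

The limit solves $\mathcal L\rho=0$ with its data. It solves the momentum equation with stress $\overline S-\overline pI$. The initial momentum is retained, because the inertial and pressure fluxes are bounded in $L^\infty L^1$.

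By (P), in Limit II we have, for every $B\in\mathcal C$,

$$\mathcal L\overline B=-\mathbb E\big[(XB'(X)-B(X))Y\big]\quad\text{with data }(B(\rho_0),B(\rho_B)).\tag{5.3}$$

In Limit I, (3.2) gives (5.3) with "$\le$" for $B=H^{(k)}$.

### 5.2. The oscillation of the pressure

The next lemma is a version of Lions' commutator argument [18] for general multipliers.

**Lemma 5.1.** *In Limit II, let $z_n=\sum_i\zeta_ib_i(\rho_n)$ be a finite sum, with $\zeta_i\in C_c^\infty(Q)$ and bounded $b_i\in\mathcal C$. Let $\overline z$ be its weak limit. Let $P$ be a vector-valued kernel, smooth on $\mathbb R^3\setminus\{0\}$ and homogeneous of degree $-2$. Then, for every $\zeta\in C_c^\infty(Q)$,*

$$\iint\zeta\,\big(S(\nabla u_n)-p(\rho_n)I\big):\nabla P*(z_n-\overline z)\to0.\tag{5.4}$$

*Proof.* We have $\partial_tz_n+\operatorname{div}(z_nu_n)=g_n$, with $g_n$ bounded in $L^r(Q)$. In particular $z_n\to\overline z$ in $C_w([0,T];L^2)$.

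Let $P_h=P\,\chi(\cdot/h)$, where $\chi\in C_c^\infty$ equals one near the origin. Put $\phi=P_h*z_n$. Then $\|\phi\|_\infty\le Ch$, and

$$(\partial_t+u_n\cdot\nabla)\phi(x)=P_h*g_n(x)+\int(u_n(x)-u_n(y))\cdot\nabla P_h(x-y)\,z_n(y)\,dy.$$

Let $\vartheta=1-3/r+3/\ell>0$. Young's inequality and the bound $\|u(\cdot+y)-u\|_\ell\le C|y|^\vartheta\|\nabla u\|_r$ show that the right side is $O(h^\vartheta)$ in $L^rL^\ell$. Test the momentum equation with $\zeta\phi$ and use (4.2):

$$\Big|\iint\zeta(S_n-p_nI):\nabla P_h*z_n\Big|\le Ch^\vartheta\quad\text{uniformly in }n.$$

By Calderón–Zygmund theory and scaling, the operators $f\mapsto\nabla P_h*f$ are uniformly bounded on $L^{s'}$. They tend to zero on smooth functions, so $\nabla P_h*\overline z\to0$ in $L^{s'}$ as $h\to0$.

For fixed $h$ the kernel $P-P_h$ is smooth. Hence $\nabla(P-P_h)*(z_n-\overline z)\to0$ locally uniformly as $n\to\infty$.

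Finally, $S_n-p_nI$ is bounded in $L^s_{\rm loc}$, and its artificial parts tend to zero there. Letting $n\to\infty$ and then $h\to0$ proves (5.4). ∎

**Lemma 5.2.** *In both limits,*

$$\mathbb E|p(X)-p(\rho)|^{r'}\in L^1(Q),\tag{5.5}$$

*and $\rho$ satisfies the renormalized continuity equation with its data.*

*Proof.* In Limit I, $p_n$ and $\rho_n$ are bounded in $L^{r'}(Q)$. This gives (5.5), and Lemma 2.1 gives the renormalized equation.

Consider Limit II. Apply Lemma 5.1 to the kernel of $\nabla\Delta^{-1}$, with $\zeta=1$ on the supports of the $\zeta_i$. For $Z=\sum\zeta_ib_i(X)$ we obtain

$$\Big|\iint\mathbb E[(p(X)-\overline p)Z]\Big|\le C\sup_n\|S(\nabla u_n)\|_{L^{r'}(Q)}\Big(\iint\mathbb E|Z|^r\Big)^{1/r}.$$

The constant does not depend on the supports. By density and duality,

$$\mathbb E|p(X)-\overline p|^{r'}\in L^1(Q).\tag{5.6}$$

Let $c=\overline p^{1/\gamma}\ge\rho$. For $X\le c$ we have $c^{\gamma-1}(c-X)\le c^\gamma-X^\gamma$. Hence

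$$0\le\overline p-p(\rho)\le\gamma c^{\gamma-1}\mathbb E(c-X)_+\le\gamma\,\mathbb E|p(X)-\overline p|.$$

Together with (5.6), this proves (5.5).

For the renormalized equation we follow [11]. By (5.3), $\mathcal L\overline{T_k}=g_k$, where

$$|g_k|\le Ck\,\mathbb E[1_{X>k}|Y|]\le Ck^{1-\gamma}\,\mathbb E[p(X)|Y|].$$

Let $B'$ be supported in $[0,L]$, and let $k>2L$. Where $\overline{T_k}\le L$, the event $X\le2L$ has probability at least $1/2$. At such points,

$$\overline p\le(2L)^\gamma+2\,\mathbb E|p(X)-\overline p|.$$

By (5.6) and Hölder's inequality, $\|B'(\overline{T_k})g_k\|_{L^1(Q)}\le C_Lk^{1-\gamma}\to0$. Apply Lemma 2.1 to $B(\overline{T_k})$ and let $k\to\infty$. Every element of $\mathcal C$ is such a $B$ plus a linear function. ∎

### 5.3. The defect

Define

$$\delta=\overline H-H(\rho)\ge0,\qquad \mathcal N=-\mathcal L\delta-(\overline p-p(\rho))\operatorname{div}u\in\mathcal D'(Q).$$

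The pressure is a positive combination of powers greater than one. Therefore $\overline p-p(\rho)=c_*\delta$, with $c_*$ bounded above and away from zero. In Limit II, $c_*=\gamma-1$. By (5.5), $\delta\in L^{r'}(Q)$ and $\operatorname{Cov}(p(X),Y)\in L^1(Q)$. Both vanish on $\{\rho=0\}$, where $X=0$.

Let $\delta_k=\overline{H^{(k)}}-H^{(k)}(\rho)$, so that $0\le\delta_k\le\delta$. Subtracting the renormalized equation from (5.3) gives

$$\mathcal L\delta_k+\big(\overline{T_k\circ p}-T_k(p(\rho))\big)\operatorname{div}u\le-\operatorname{Cov}(T_k(p(X)),Y)$$

with zero data. Since $T_k$ is 1-Lipschitz, (5.5) justifies dominated convergence as $k\to\infty$. Hence

$$\mathcal L\delta+c_*\delta\operatorname{div}u\le-\operatorname{Cov}(p(X),Y)\quad\text{with zero data}.\tag{5.7}$$

In particular, $\mathcal N$ is a Radon measure on $Q$, and

$$\mathcal N\ge\operatorname{Cov}(p(X),Y)\,dt\,dx.\tag{5.8}$$

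## 6. The sign of the source

**Proposition 6.1.** *In both limits, $\mathcal N\ge0$.*

### 6.1. Limit II in case (L)

By (5.8), it suffices to prove that $\operatorname{Cov}(p(X),Y)\ge0$ a.e. Put

$$V_k=\min\big\{\operatorname{Var}p(X),\ \mathbb E[p(X)^21_{p(X)>k}]\big\}.$$

By (5.5) with $r=2$, we have $\operatorname{Var}p(X)\in L^1(Q)$ and $V_k\to0$ a.e. Let $\mu$ be a weak-* limit of $|\nabla u_n|^2$.

Fix $k$. Let $(t_0,x_0)$ be a Lebesgue point of $A$, $V_k$, $\operatorname{Var}p(X)$ and $\operatorname{Cov}(T_k(p(X)),Y)$, at which $\mu$ has finite upper density. Almost every point has these properties.

Put $A_0=A(t_0,x_0)$, and define a matrix $L(\xi)$ by

$$L(\xi)e\cdot e'=A_0(e\otimes\xi):(e'\otimes\xi).$$

By (1.3) and scaling, $L(\xi)e\cdot e\ge\frac c2|e|^2|\xi|^2$. Let $P$ be the kernel with Fourier symbol $-iL(\xi)^{-\mathsf T}\xi$. Parseval's identity gives, for $w\in H^1(\mathbb R^3)$,

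$$\int A_0\nabla w:\nabla P*y=\int y\operatorname{div}w.\tag{6.1}$$

Moreover, $\operatorname{div}P*y=\mathsf My$, where $\mathsf M$ is the multiplier of order zero with **positive** symbol $\xi\cdot L(\xi)^{-\mathsf T}\xi$.

Let $\zeta$ be a standard cutoff in the space–time ball $O_h$ of radius $h$ about $(t_0,x_0)$. Set

$$y_n=\zeta\big(T_k(p(\rho_n))-\overline{T_k\circ p}\big).$$

Lemma 5.1 gives

$$\iint\zeta A\nabla u_n:\nabla P*y_n-\iint\zeta p(\rho_n)\,\mathsf My_n\to0.\tag{6.2}$$

**The viscous term.** Replace $A$ by $A_0$. As $n\to\infty$, the error is at most

$$C\|A-A_0\|_{L^4(O_h)}\,\mu(\overline{O_h})^{1/2}\,k|O_h|^{1/4},$$

which is $o(|O_h|)$ as $h\to0$. Next use (6.1) with $w=\zeta u_n$. The terms containing $\nabla\zeta$ vanish in the limit, because $y_n\to0$ in $C([0,T];H^{-1}(\mathbb R^3))$. So the first integral in (6.2) tends to

$$\iint\zeta^2\operatorname{Cov}(T_k(p(X)),Y),$$

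up to $o(|O_h|)$.

**The pressure term.** For $m>k$, write

$$\zeta p(\rho_n)=y_n+\tilde y_n+\zeta\,\overline{T_m\circ p}+\zeta\big(p(\rho_n)-T_m(p(\rho_n))\big),$$

where $\tilde y_n$ is $\zeta(T_m-T_k)(p(\rho_n))$ minus its weak limit. Pair each of the four terms with $\mathsf My_n$.

- The first pairing is nonnegative.
- The function $T_m-T_k$ is 1-Lipschitz and vanishes on $[0,k]$, so $\operatorname{Var}[(T_m-T_k)(p(X))]\le V_k$. In the limit, the second pairing is at most $C(\iint\zeta^2V_k)^{1/2}(\iint\zeta^2\operatorname{Var}p(X))^{1/2}$ in absolute value.
- The third tends to zero, since $\mathsf My_n\rightharpoonup0$.
- The fourth tends to zero as $m\to\infty$, uniformly in $n$. This follows from (4.2), since $\mathsf My_n$ is bounded in every Lebesgue space with exponent in $(1,\infty)$.

Divide (6.2) by $\iint\zeta^2$ and let $h\to0$. We obtain

$$\operatorname{Cov}(T_k(p(X)),Y)\ge-C\big(V_k\operatorname{Var}p(X)\big)^{1/2}\quad\text{a.e.},$$

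with $C$ independent of $k$. Letting $k\to\infty$ proves the claim. ∎

### 6.2. Limit I, and Limit II in case (N)

**Step 1: comparison of energy balances.** Define the measure

$$\mathcal M=\lim_n\,(S_n:\nabla u_n)-\overline S:\nabla u\quad\text{on }Q.$$

By monotonicity, $\mathcal M\ge0$.

Put $w_n=v_n-v$ and $\sigma_n=S(\nabla u_n)$. In Limit II also put

$$\tilde w_n=\alpha_n^{1/q}v_n,\qquad\tilde\sigma_n=\alpha_n^{1/q'}|\nabla u_n|^{q-1}.$$

In Limit I set $\tilde w_n=\tilde\sigma_n=0$. Let $\mu$ be the weak-* limit on $\overline Q$ of

$$|\nabla w_n|^r+|\sigma_n|^{r'}+|\nabla\tilde w_n|^q+\tilde\sigma_n^{q'}.$$

It is a finite measure.

Let $\varphi=\chi(t)\zeta(x)$, with smooth, nonnegative, compactly supported factors. Lemma 2.3 applies to each approximate solution, with exponent $q$. It also applies to the limit, because $\rho u\in\mathcal J$ and $\overline S-\overline pI\in L^{r'}_{\rm loc}$.

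The right sides of (2.3) converge. Indeed, interpolating the bounds on $\rho_nu_n$ in $\mathcal J$ and in $L^\infty L^1$, and using $1/a+2/\ell<1$, shows that $\rho_n|u_n||v_n|^2$ is equi-integrable. So (P) applies. Likewise, (P) gives $p_nv_n\rightharpoonup\overline pv$ and $H_nu_n\rightharpoonup\overline Hu$.

For the pressure work, we use (3.2) in Limit I. In Limit II we use the identity $\partial_tH_n+\operatorname{div}(H_nu_n)=-p_n\operatorname{div}u_n$, which follows by truncation since $p_n\in L^{q'}(Q)$. Similarly $\mathcal LH(\rho)=-p(\rho)\operatorname{div}u$, since $p(\rho)\le\overline p\in L^{r'}_{\rm loc}$. Consequently,

$$\limsup_n\iint\varphi\,p_n\operatorname{div}u_n\le-\langle\mathcal L\overline H,\varphi\rangle=\langle\mathcal N,\varphi\rangle+\iint\varphi\,\overline p\operatorname{div}u.$$

Subtracting the two identities (2.3) now gives

$$\langle\mathcal M-\mathcal N,\varphi\rangle\le\limsup_n\iint\big(|\sigma_n||w_n|+\tilde\sigma_n|\tilde w_n|\big)|\nabla\varphi|.\tag{6.3}$$

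The right side is the flux that may survive because of vacuum.

**Step 2: a Poincaré inequality.** Let $m\in\{r,q\}$ and $\theta>0$. There are $\theta_1>0$ and $C_\theta$ with the following property. If $O\subset\mathbb R^3$ is a ball of radius $h$, and $E\subset O$ satisfies $|O\setminus E|\le\theta_1|O|$, then

$$\|w\|_{L^m(O)}\le\theta h\|\nabla w\|_{L^m(O)}+C_\theta h^{3/m-3}\int_E|w|.\tag{6.4}$$

By scaling, take $h=1$. If (6.4) failed, there would be $w_i,E_i$ with $\|w_i\|_m=1$, $\|\nabla w_i\|_m\le1/\theta$, $|O\setminus E_i|\to0$ and $\int_{E_i}|w_i|\to0$. This contradicts Rellich's theorem.

**Step 3: blow-up at a point of the fluid.** Let $\Theta=\mathcal M-\mathcal N$. Disintegrate $\Theta$ and $\mu$ in time as $\Theta_t\,dt$ and $\mu_t\,dt$, plus parts carried by a null set of times. For a.e. $t_0$, their averages over $I_\tau=[t_0-\tau,t_0+\tau]$ converge weakly to $\Theta_{t_0}$ and $\mu_{t_0}$ as $\tau\to0$. In particular, $\mu(I_\tau\times\overline\Omega)=O(\tau)$.

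Fix such a $t_0$. Let $x_0$ be a Lebesgue point of $\rho(t_0)$ with $\rho(t_0,x_0)=2c_0>0$, at which $\Theta_{t_0}$ and $\mu_{t_0}$ are differentiable with finite densities. Let $O$ be the spatial ball of radius $h$ about $x_0$, and put

$$E=O\cap\{\rho(t_0)>c_0\}.$$

Given $\theta$, inequality (6.4) applies for all small $h$.

For $w\in W^{1,r}(\Omega)$ and $t\in I_\tau$,

$$c_0\int_E|w|\le\int_\Omega\rho_n(t)|w|+\|\rho_n(t)-\rho(t_0)\|_{(W^{1,r})^*}\|w\|_{W^{1,r}}.\tag{6.5}$$

By (5.1), the dual norm tends to zero uniformly on $I_\tau$ when $n\to\infty$ and then $\tau\to0$.

Next, $\rho_n|w_n|\to0$ in $L^1(Q)$, by (5.2) and equi-integrability. The kinetic energy bound gives

$$\int_\Omega\rho_n|w_n|\le C(1+\|v(t)\|_\ell)\in L^r(0,T).$$

Hence $\int_\Omega\rho_n|w_n|\to0$ in $L^r(0,T)$. In Limit II we also have $\int_\Omega\rho_n|\tilde w_n|\le C\alpha_n^{1/q}$.

For fixed $h$ and $\theta$, (6.4) and (6.5) therefore give, as $\tau\to0$,

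$$\limsup_n\|w_n\|_{L^r(I_\tau\times O)}\le\theta h\,\mu(I_\tau\times\overline O)^{1/r}+o(\tau^{1/r}).$$

The same estimate holds for $\tilde w_n$, with $q$ in place of $r$.

In (6.3), take $\varphi=\tau^{-1}\chi((t-t_0)/\tau)\,\zeta((x-x_0)/h)$, where $\chi$ and $\zeta$ are nonnegative unit bumps of integral one. Apply Hölder's inequality and let $\tau\to0$:

$$\big\langle\Theta_{t_0},\zeta((\cdot-x_0)/h)\big\rangle\le C\theta\,\mu_{t_0}(\overline O).$$

Divide by $h^3$, let $h\to0$, and then let $\theta\to0$. The density of $\Theta_{t_0}$ at $x_0$ is nonpositive.

Thus, a.e. on $\{\rho>0\}$, the Lebesgue density of $\mathcal N$ is at least that of $\mathcal M$, and so is nonnegative. On $\{\rho=0\}$ it is nonnegative by (5.8). The singular part of $\mathcal N$ is also nonnegative by (5.8). Hence $\mathcal N\ge0$. ∎

## 7. Proof of the Theorem

We apply the following argument first to Limit I, which produces $\alpha$-solutions, and then to Limit II.

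**Strong convergence of the density.** Extend $\delta$ by zero to the set $U$ of Lemma 2.1. By (5.7), the distribution $\mathcal L\delta+c_*\delta\operatorname{div}u$ on $U$ is bounded above by an integrable function. It is therefore a measure with absolutely continuous positive part. It vanishes outside $\overline Q$, and it is nonpositive in $Q$ by Proposition 6.1. Since $\partial Q$ is a null set,

$$\mathcal L\delta+c_*\delta\operatorname{div}u\le0\quad\text{with zero data}.$$

Apply case 2 of Lemma 2.2 in Limit I, and case 1 in Limit II. We get $\delta=0$, and so $\mathcal N=0$. Strict convexity of $H$ gives $X=\rho$. Thus $\rho_n\to\rho$ in measure and $\overline p=p(\rho)$.

**Identification of the stress.** For a linear stress this follows from weak convergence. Otherwise we use (6.3) with $\mathcal N=0$. Take $\varphi=\chi(t)\zeta_h(x)$, where $\zeta_h=0$ for $d\le h$, $\zeta_h=1$ for $d\ge2h$, and $|\nabla\zeta_h|\le C/h$. By Hölder's and Hardy's inequalities,

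$$\langle\mathcal M,\chi\zeta_h\rangle\le C\big(e_h^{1/r'}+e_h^{1/q'}\big),\qquad e_h=\mu\big([0,T]\times\{h\le d\le2h\}\big).$$

Since $\mu$ is finite, $e_h\to0$ as $h\to0$. Hence $\mathcal M=0$, including on the vacuum set. In particular, for $0\le\varphi\in C_c(Q)$,

$$\limsup_n\iint\varphi\,S(\nabla u_n):\nabla u_n\le\iint\varphi\,\overline S:\nabla u.$$

Minty's argument gives $\overline S=S(\nabla u)$. Together with §5.1 and Lemma 5.2, this shows that $(\rho,u)$ is a renormalized weak solution.

**The energy inequality.** By (5.2) and the convergence of the density, we may assume that $\rho_n\to\rho$ and $\sqrt{\rho_n}\,v_n\to\sqrt\rho\,v$ a.e. The term $\mathcal E(\tau)$ in (1.4) passes to the limit by Fatou's lemma. The viscous term is lower semicontinuous by monotonicity. The term $\rho_nv_n\cdot(u_B\cdot\nabla)u_B$ converges weakly. The remaining integrand is

$$\Lambda\big(\tfrac12\rho_n|v_n|^2+H_n\big)+p_n\operatorname{div}u_B+\rho_nv_n\cdot(v_n\cdot\nabla)u_B.\tag{7.1}$$

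In Limit I it is equi-integrable, so (1.4) holds for all $\Lambda\ge0$. This completes the construction of $\alpha$-solutions.

In Limit II, (7.1) is nonnegative when $\Lambda\ge C(\gamma,r)\|\nabla u_B\|_\infty$, and Fatou's lemma applies.

Finally, assume (N), or (L) with $\gamma>3/2$. By (4.1) and Sobolev embedding, $S_n$ and $\rho_nu_n\otimes u_n$ are bounded in $L^s(Q)$ for some $s>1$. As in [17], test the momentum equation with $\mathcal B[1_{\{d<h\}}-\langle1_{\{d<h\}}\rangle]$. This gives, for some $c_1>0$,

$$\iint_{\{d<h\}}p_n\le Ch^{c_1}\quad\text{uniformly in }n.$$

With (4.1) and (4.2), it follows that $p_n$ is equi-integrable on all of $Q$. Hence (7.1) converges in $L^1(Q)$, and (1.4) holds for every $\Lambda\ge0$. ∎
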